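# Birational maps between moduli spaces of vector bundles over algebraic surfaces

Claude

*Autonomous unpublished manuscript*

In this note we find every birational map between two moduli spaces of sheaves with large second Chern class, when the underlying surfaces have ample canonical bundles. The outcome is a birational Torelli theorem: the function field of the moduli space determines the surface, the rank and the discriminant.

By the work of Gieseker–Li [GL] and O'Grady [OG1], these moduli spaces are irreducible and their birational type does not depend on the polarization. In rank two, J. Li described their Picard groups by determinant line bundles [Li3]. Using holomorphic two-forms, he also showed that under some extra hypotheses they are of general type when the surface is [Li2]. See [OG2] for higher rank and [Ya] for a recent survey.

Over curves, Kouvidakis and Pantev [KP] classified the isomorphisms between moduli spaces. Their theorem has no birational version, because for coprime rank and degree these spaces are rational [KS]. Over K3 surfaces, Fourier–Mukai transforms produce many birational maps (see [Yo]). The closest earlier result known to me is the theorem of Belmans, Oberdieck and Rennemo [BOR] on isomorphisms between Hilbert schemes of points.

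Let $X$ be a smooth complex projective surface, $H$ an ample line bundle, $r\ge2$ and $I\in\operatorname{Pic}X$. Let $M$ be the moduli space of $H$-semistable sheaves of rank $r$, determinant $I$ and second Chern class $d$. Put $\Delta=2rd-(r-1)I^2$. Let $M'$ be a second such space, with data $(X',H',r',I',d')$.

If $r=r'$ and $\Delta=\Delta'$, let $\mathcal S$ be the set of triples $(\varphi,\pm,L)$, where $\varphi:X\to X'$ is an isomorphism and $L\in\operatorname{Pic}X$ satisfies $I^{\pm1}\otimes L^r\cong\varphi^*I'$. When $r=2$ we allow only the sign $+$. If $r\ne r'$ or $\Delta\neq\Delta'$, let $\mathcal S$ be empty. For large $d$, each triple defines a birational map
$$\Phi(\varphi,\pm,L):M\dashrightarrow M',\qquad E\longmapsto\varphi_*(E^{\pm}\otimes L),$$
where $E^+=E$ and $E^-=E^\vee$.

**Main theorem.** *Suppose $K_X$ and $K_{X'}$ are ample. There is an integer $N$, depending on $(X,H,r,I)$ and $(X',H',r',I')$, such that for $d,d'\ge N$ the map*
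$$\Phi:\mathcal S\longrightarrow\operatorname{Bir}(M,M')$$
*is bijective. In particular, $M$ and $M'$ are birational if and only if $r=r'$, $\Delta=\Delta'$, and there is an isomorphism $\varphi:X\to X'$ with $\varphi^*I'\equiv\pm I$ modulo $r\operatorname{Pic}X$.*

Thus $\operatorname{Bir}(M)$ is an extension, by the $r$-torsion of $\operatorname{Pic}X$, of the group of pairs $(\varphi,\pm)$ that preserve $I$ modulo $r$. The proof also shows that $M$ is of general type, so the classification is the same up to stable birational equivalence.

The main difficulty is that $M$ is in general singular, and its singularities may prevent pluricanonical forms from extending to a resolution. In §1 we overcome this with theta functions that vanish to very high order at obstructed sheaves. In §2 we study the sheaves with one singular point. In §3 we show that a birational map preserves the locus of these sheaves and is determined by its effect there.

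## 1. Construction of pluricanonical forms on moduli spaces

We first fix conventions. Throughout, $K=K_X$ is ample, so $5K$ is very ample [Bo]. By [GL, Theorem 0.3] we may and do take $H=K$. We fix an integer $k\ge rK^2$. Saying that $d$ is *large* means that it exceeds a bound depending on $(X,r,I,k)$.

A subscript $0$ denotes the traceless part, and $\operatorname{ad}E=\mathcal End(E)_0$. For a smooth curve $C\subset X$, let $\operatorname{Bun}(C)$ be the stack of rank $r$ bundles on $C$ with determinant $I|_C$. It is smooth and irreducible. In genus at least two, the stable bundles are dense in it and the non-semistable ones have codimension at least two.

Write $M=R/\!/G$, where $R$ is the semistable locus of the usual Quot scheme with fixed determinant and $G$ is a projective linear group. Let $\mathcal F$ be the universal sheaf and $\pi:R\times X\to R$ the projection. Put
$$P=R\mathcal Hom(\mathcal F,\mathcal F)_0,\qquad \lambda=\det R\pi_*P .$$
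On the locus of unobstructed stable sheaves, $\lambda$ descends to the canonical bundle of $M$. There the Grothendieck–Riemann–Roch theorem gives, in the rational Picard group,
$$\lambda=\tfrac12\,\pi_*\bigl(\Delta(\mathcal F)\cdot K\bigr),\qquad \Delta(\mathcal F)=2rc_2(\mathcal F)-(r-1)c_1(\mathcal F)^2. \tag{1.1}$$

The following lemma lists the results on $M$ that we quote.

**Lemma 1.1.**

1. *Fix a line bundle $L$ and an integer $c$. For $d\gg0$, $R$ is normal and irreducible, $M$ has the expected dimension, and the $\mu$-stable bundles are dense. The points $F\in R$ which are not $\mu$-stable, or have $\operatorname{Hom}(F,F\otimes L)_0\neq0$, form a closed set of codimension greater than $c$.*
2. *There is $\beta\geq1$, independent of $d$, such that $\dim\operatorname{Ext}^2(F,F)_0\le\beta$ for all $\mu$-semistable $F$ of rank $r$.*
3. *For large $d$ there is a birational morphism $\gamma:M\to U$ onto a normal projective variety, and an ample $\mathbb Q$-line bundle on $U$ whose pull-back to $R$ is $\lambda$. The fiber of $\gamma$ through a $\mu$-stable $F$ consists of the subsheaves of $F^{\vee\vee}$ having the same colength as $F$ at every point. It is a point if $F$ is locally free, it is $\mathbb P^{r-1}$ if $F$ has colength one, and otherwise it has dimension at least $2r-2$.*

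*Proof.* For (1) see [GL], [OG1] and [HL, Chapter 9]. For (2) see [HL, §4.5] or [OG2, (1-6)]. In (3), $\gamma$ is the Stein factorization of the morphism of Le Potier and Li to the Uhlenbeck compactification ([Li1], [HL, §8.2]). The fibers are described in [HL, §8.2] and [EL]. By (1.1), the determinant line bundle defining $\gamma$ is a positive rational multiple of $\lambda$ outside codimension two, hence on all of the normal variety $R$. ∎

We denote this $\mathbb Q$-line bundle on $U$ by $\lambda$ too. We shall often use the following consequence of Serre duality.

> **(1.2)** Let $F$ be locally free along distinct smooth curves $C_1,\dots,C_s$, and suppose $\operatorname{Hom}(F,F(K+\sum C_i))_0=0$. Then the deformations of $F$ with fixed determinant are unobstructed, and restriction to $\prod\operatorname{Bun}(C_i)$ is smooth at $F$.

We now construct the theta functions. Let $n$ be a multiple of $r$ and put $p=[n^{2/3}]$. A smooth $C\in|nK|$ has genus $g=1+\frac12n(n+1)K^2$, and $\mathcal O_C(pK)$ has degree $b=pnK^2$. We consider pairs $(C,D)$, where $D$ is an effective divisor of degree $g-1-b$ on such a curve $C$. These pairs form an irreducible family.

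**Lemma 1.2.** *Let $n$ be sufficiently large. For every smooth $C\in|nK|$ and general $D$, there is $V\in\operatorname{Bun}(C)$ with $H^*(C,\operatorname{ad}V(pK+D))=0$.*

*Proof.* Let $J$ be the Jacobian of $C$, and let $\Sigma$ be the set of $\eta\in J[r]$ with $H^0(\eta(pK))\ne0$. Let $W_b\subset\operatorname{Pic}^b(C)$ be the locus of effective classes. Then $\Sigma$ is in bijection with a fiber of the finite morphism
$$W_b\longrightarrow J,\qquad A\longmapsto A(-pK)^{\otimes r}.$$
Embed $J$ by three times a theta divisor. By Poincaré's formula, the pulled-back hyperplane class has degree $(3r^2)^b\,g!/(g-b)!$ on $W_b$. This degree bounds the number of points in a fiber, so $|\Sigma|\le(3r^2g)^b$. Since $b\log g=o(g)$, we have $r^3|\Sigma|<4^g$ for large $n$.

Among all pairs $(\eta_1,\eta_2)\in J[r]^2$, a proportion at least $1/r$ has trivial Weil pairing. For each non-zero $(i,j)\in(\mathbb Z/r)^2$, the element $\eta_1^i\eta_2^j$ is equidistributed over a subgroup $J[r_1]$ with $r_1\ge2$. It therefore lies in $\Sigma$ for a proportion at most $|\Sigma|/4^g$ of the pairs. Hence some pair with trivial Weil pairing has $\eta_1^i\eta_2^j\notin\Sigma$ for all $(i,j)\neq0$.

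This pair defines a homomorphism $\pi_1(C)\to(\mathbb Z/r)^2\subset PGL(r)$, the subgroup being generated by two matrices that commute up to a primitive $r$-th root of unity. The obstruction to lifting it to $GL(r)$ is the Weil pairing, which vanishes. We obtain a bundle $V$ of degree zero with
$$\operatorname{ad}V=\bigoplus_{(i,j)\ne0}\eta_1^i\eta_2^j .$$
As $r$ divides $\deg I|_C$, we can twist $V$ so that $\det V=I|_C$. No summand of $\operatorname{ad}V(pK)$ has a section. This remains true when we add general points one at a time, until the degree reaches $g-1$. ∎

Put $h=h^0(X,(p-1)K)$, which grows like $n^{4/3}$. We fix $n$ so large that Lemma 1.2 holds and
$$\epsilon:=\frac{2n\beta}{h}<\frac1{12k+1}. \tag{1.3}$$

Given $(C,D)$, consider the direct image on $R$ of $P|_{R\times C}(pK+D)$. Its cohomology at $F$ is $\operatorname{Ext}^i_C(F|_C,F|_C(pK+D))_0$ for $i=0,1$, and its Euler characteristic is zero. Locally it is therefore given by a square matrix. The determinant of this matrix is a $G$-invariant section $\theta_{C,D}$ of a line bundle.

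By Grothendieck–Riemann–Roch and (1.1), this line bundle has class $\pi_*(\Delta(\mathcal F)\cdot C)=2n\lambda$. So a power of $\theta_{C,D}$ comes from $U$. Whenever $\theta_{C,D}\ne0$, we obtain an effective $\mathbb Q$-divisor on $U$,
$$\Theta=\Theta_{C,D}=\frac\beta h\operatorname{div}\theta_{C,D}\ \sim_{\mathbb Q}\ \epsilon\lambda .$$

Let $M^\circ\subset M$ be the set of $\mu$-stable sheaves at which some $\theta_{C,D}$ does not vanish. By Lemma 1.1(3), $M^\circ=\gamma^{-1}(U^\circ)$ for an open set $U^\circ\subset U$.

The following observation is the reason for our choice of line bundle on $C$.

> **(1.4)** Let $F$ be $\mu$-semistable, and let $\phi:F^{\vee\vee}\to F^{\vee\vee}(K)$ and $\sigma\in H^0((p-1)K)$ be non-zero. Then $\sigma\phi$ does not vanish at the generic point of $C$.

Indeed, otherwise we would get a non-zero map $F^{\vee\vee}\to F^{\vee\vee}((p-n)K)$, which is impossible since $p<n$.

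**Lemma 1.3.** *If $F\in M^\circ$, then $F$ and $F^{\vee\vee}$ are unobstructed, so $M^\circ$ is smooth. For large $d$, the complement of the preimage of $M^\circ$ in $R$ has codimension greater than $k+1$.*

*Proof.* Suppose $\theta_{C,D}(F)\ne0$. Then $F$ is locally free along $C$, for otherwise $F|_C$ would have a non-zero traceless map onto part of its torsion. By (1.4), $\operatorname{Hom}(F^{\vee\vee},F^{\vee\vee}(K))_0=0$. This group contains $\operatorname{Hom}(F,F(K))_0$, so the first assertion follows by duality.

Suppose the complement has a component of codimension at most $k+1$. By Lemma 1.1(1), its general point $F$ is $\mu$-stable and satisfies $\operatorname{Hom}(F,F(K+(k+2)nK))_0=0$. Choose $k+2$ general pairs $(C_i,D_i)$. By (1.2) and Lemma 1.2, the common zero set of the $\theta_{C_i,D_i}$ has codimension $k+2$ at $F$. But it contains the component, a contradiction. ∎

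Let $m$ be sufficiently divisible. A section $s\in H^0(U,m\lambda)$ restricts to an $m$-canonical form on $M^\circ$. We regard it as a rational form $\omega_s$ on any smooth projective model $W$ of $M$, and we now estimate its poles. The first inequality in (2) below is a version for sheaves of the formula relating discrepancies to the Jacobian ideal of a local complete intersection [EMY].

**Lemma 1.4.** *To each divisorial valuation $v$ of $\mathbb C(M)$ one can attach integers $a(v)$ and $o(v)\ge0$ with the following properties.*

1. $\operatorname{ord}_v\omega_s=v(s)+m\,a(v)$ *for all $s$.*
2. $a(v)\ge-o(v)$, *and* $o(v)\le v(\Theta)$ *for every* $\Theta=\Theta_{C,D}$.
3. *If $o(v)=0$ and the center of $v$ in $U$ is disjoint from $U^\circ$, then $a(v)\ge k+1$.*

*Proof.* Realize $v$ by a prime divisor on $W$. Let $\mathcal O$ be the strict henselization of its local ring, with uniformizer $t$. The fraction field of $\mathcal O$ has trivial Brauer group, so the generic point of $M$ is represented by a sheaf over this field. By Langton's theorem [HL, 2.B.1], this sheaf extends to a flat family of semistable sheaves over $\mathcal O$.

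Spreading out gives a morphism $V\to R$, where $V\to W$ is étale and $V$ contains a prime divisor $V_0$ over the given one. We pull $P$ back to $V\times X$.

Over $\mathcal O$, the module $R^0\pi_*P$ is zero and $R^2\pi_*P$ has finite length, which we call $o(v)$. The Kodaira–Spencer map $\kappa:T_V\to R^1\pi_*P$ is generically an isomorphism. Taking determinants, we see that (1) holds with
$$a(v)=\operatorname{length}(\operatorname{coker}\kappa)-o(v).$$
In particular $a(v)\ge-o(v)$.

Next we bound $o(v)$, which we may assume positive. The module $R^2\pi_*P$ has at most $\beta$ generators, so it has a summand $\mathcal O/t^e$ with $e\ge o(v)/\beta$. By base change and Serre duality over $\mathcal O/t^e$, the family has a traceless homomorphism $\phi:\mathcal F\to\mathcal F(K)$ modulo $t^e$ whose reduction modulo $t$ is non-zero.

Let $u$ be the square matrix over $\mathcal O$ with determinant $\theta_{C,D}$. Multiply $\phi$ by a basis of $H^0((p-1)K)$, restrict to $C$, and multiply by the canonical section of $\mathcal O_C(D)$. This gives $h$ vectors in the kernel of $u$ modulo $t^e$. By (1.4) they are linearly independent modulo $t$. Hence $t^{eh}$ divides $\det u$, and $v(\Theta)\ge\beta e\ge o(v)$. This proves (2).

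For (3), let $R_0\subset R$ be the closure of the $G$-translates of the image of $V_0$. By Lemma 1.3 it has codimension at least $k+2$. A general point $w\in V_0$ maps to a smooth point $F$ of $R_0$. Since $o(v)=0$, $R$ is smooth at $F$, and the fiber of $R^1\pi_*P$ at $w$ is $\operatorname{Ext}^1(F,F)_0$.

This space is the quotient of $T_FR$ by the tangent space to the orbit of $F$, and the orbit lies in $R_0$. So the image of $T_wV_0$ in $\operatorname{Ext}^1(F,F)_0$ has codimension at least $k+2$. The image of $T_wV$ then has codimension at least $k+1$. Therefore $\operatorname{coker}\kappa$ has length at least $k+1$. ∎

When the center of $v$ meets $U^\circ$, property (1) shows that $a(v)$ is the usual discrepancy of $v$ over the smooth variety $M^\circ$.

**Proposition 1.5.** *Let $d$ be large and $m$ sufficiently divisible. Every regular $m$-canonical form on $W$ is $\omega_s$ for some $s\in H^0(U,m\lambda)$. Conversely, $\omega_s$ is regular whenever $\operatorname{div}s\ge m\Theta$ for some $\Theta=\Theta_{C,D}$. These forms have no base points on $U^\circ$, and the $m$-canonical map identifies $U^\circ$ with an open subset of its closed image $Y$. In particular $M$ is of general type.*

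*Proof.* A regular form on $W$ is regular on the smooth variety $M^\circ$. By Lemma 1.3 and the normality of $R$, it extends to an invariant section on $R$, which comes from $U$. The converse follows from Lemma 1.4(1) and (2).

The sections with $\operatorname{div}s\ge m\Theta$ form the linear system $m\Theta+|m(1-\epsilon)\lambda|$. For divisible $m$, this system embeds $U\setminus\Theta$. Finitely many of these open sets cover $U^\circ$. So $U^\circ\to Y$ is a birational morphism which is locally an immersion, hence an open immersion. ∎

## 2. Sheaves with one singular point

We now study the first boundary stratum of $M$. Our aim is to bound the order to which a pluricanonical form can vanish along it, by a constant independent of $d$.

Let $M^1\subset M^\circ$ be the open set of sheaves $F$ such that $F^{\vee\vee}/F$ has length at most one. Let $B\subset M^1$ be the closed set where the length is one. Let $Z$ be the locally free part of the space $M^\circ$ formed with $d-1$ in place of $d$. It is smooth and irreducible. By Lemma 1.1(3), $K_Z$ has positive degree on every complete curve in $Z$. Put $S=Z\times X$.

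If $E\in Z$ and $x\in X$, then $\theta_{C,D}(E)\neq0$ for a general pair $(C,D)$, and such a $C$ avoids $x$. Thus the points of $B$ are exactly the sheaves $F=\ker(E\to Q)$, where $(E,x)\in S$ and
$$0\longrightarrow Q'\longrightarrow E_x\longrightarrow Q\longrightarrow0$$
is a one-dimensional quotient of the fiber. These data form a $\mathbb P^{r-1}$-bundle over $S$. The morphism $\gamma$ contracts its fibers and induces an injective morphism $S\to U^\circ$.

Let $I_x$ be the ideal sheaf of $x$. Since $H^2(\operatorname{ad}E)=0$, the spaces $\mathcal W_x=\operatorname{Ext}^1(I_x,\operatorname{ad}E)$ form a vector bundle on $X$, with an exact sequence
$$0\longrightarrow H^1(\operatorname{ad}E)\otimes\mathcal O_X\longrightarrow\mathcal W\longrightarrow\operatorname{ad}E\otimes K^{-1}\longrightarrow0. \tag{2.1}$$
Composing with the inclusions $I_xE\subset F\subset E$ and taking the traceless part, we get maps
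$$T_FM=\operatorname{Ext}^1(F,F)_0\longrightarrow\mathcal W_x\longrightarrow(\operatorname{ad}E\otimes K^{-1})_x , \tag{2.2}$$
which vary algebraically with $F$.

**Lemma 2.1.** *$B$ is smooth of codimension $r-1$, and is the above $\mathbb P^{r-1}$-bundle over $S$. The composite (2.2) induces an isomorphism*
$$N_{B/M}\cong\operatorname{Hom}(Q,Q')\otimes K^{-1}=\Omega_{B/S}\otimes K^{-1}.$$
*Moreover,*
$$\lambda|_B\ \text{ is the pull-back of }\ K_Z+rK_X. \tag{2.3}$$

*Proof.* Near $x$ we have $F\cong I_x\oplus\mathcal O^{r-1}$. In local coordinates $z_1,z_2$, its versal deformation is the cokernel of
$$(z_1-u_1,\ z_2-u_2,\ t_1,\dots,t_{r-1}):\mathcal O\longrightarrow\mathcal O^{r+1}.$$
This cokernel fails to be locally free exactly when all $t_i$ vanish. Since $H^2(\operatorname{ad}E)=0$, the map $\operatorname{Ext}^1(F,F)_0\to\mathcal Ext^1(F,F)_x$ is onto. So the germ of $M$ at $F$ submerses onto the local deformation space, and $B$ is smooth of codimension $r-1$. The bijective morphism from the $\mathbb P^{r-1}$-bundle to $B$ is then an isomorphism.

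The composite (2.2) factors through
$$\mathcal Ext^1(F,F)_x=\mathcal Ext^1(I_x,I_x)\oplus\mathcal Ext^1(I_x,\mathcal O)^{r-1}.$$
The first summand is spanned by the $u$-directions. It is killed, because $\mathcal Ext^1(I_x,I_x)\to\mathcal Ext^1(I_x,\mathcal O)$ is zero. The second summand maps isomorphically onto $\operatorname{Hom}(Q,Q')\otimes K_x^{-1}$. This identifies the normal bundle. By adjunction, $\lambda|_B=K_B-\det N_{B/M}=K_S+(r-1)K_X$, which is (2.3). ∎

Let $\widetilde M$ be the blow-up of $M^1$ along $B$, and let $\Xi$ be its exceptional divisor. For $r=2$ this means $\widetilde M=M^1$ and $\Xi=B$. The part of $\Xi$ over $\{E\}\times X$ is the bundle $q:\Xi_E\to X$ of flags $\ell\subset Q'\subset E_x$ with $\dim\ell=1$. Put $\xi=\operatorname{Hom}(\ell,Q)$. Then
$$\mathcal O(-\Xi)|_{\Xi_E}=\xi\otimes q^*K. \tag{2.4}$$
The line bundle $\xi$ is ample on the fibers of $q$. By the Borel–Weil theorem, $\mathcal V_j(E):=q_*\xi^j$ is the bundle associated with the $j$-th Cartan power of the adjoint representation. In particular it is a quotient of $\operatorname{Sym}^j\operatorname{ad}E$, and $\mathcal V_1(E)=(\operatorname{ad}E)^\vee$.

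**Lemma 2.2.** *For $E\in Z$, the restriction to $\Xi_E$ of the sequence*
$$0\longrightarrow T_\Xi\longrightarrow T_{\widetilde M}|_\Xi\longrightarrow\mathcal O(\Xi)|_\Xi\longrightarrow0$$
*does not split.*

*Proof.* Suppose it splits. Composing the splitting with $T_{\widetilde M}\to T_M$ and the first map of (2.2), we lift the tautological inclusion
$$\xi^{-1}\otimes q^*K^{-1}\subset q^*(\operatorname{ad}E\otimes K^{-1})$$
to $q^*\mathcal W$. For any bundle $\mathcal G$ on $X$ there is a functorial identification
$$\operatorname{Hom}(\xi^{-1}\otimes q^*K^{-1},q^*\mathcal G)=\operatorname{Hom}(\operatorname{ad}E\otimes K^{-1},\mathcal G),$$
under which the tautological inclusion corresponds to the identity. Hence (2.1) splits.

By Serre duality, the dual of (2.1) is
$$0\to\operatorname{ad}E\otimes K\to R^1p_{1*}\bigl(I_{\mathrm{diag}}\otimes p_2^*(\operatorname{ad}E\otimes K)\bigr)\to H^1(\operatorname{ad}E\otimes K)\otimes\mathcal O_X\to0,$$
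where $p_1,p_2$ are the projections of $X\times X$. Up to sign, its connecting homomorphism on global sections pulls a class in $H^1(\operatorname{ad}E\otimes K)$ back by $p_2$ and restricts it to the diagonal. So it is plus or minus the identity of $H^1(\operatorname{ad}E\otimes K)$. This space is dual to $T_EZ\ne0$, a contradiction. ∎

**Lemma 2.3.** *Let $d$ be large. For any $j>0$ and $i\le2j$, a general $E\in Z$ has $H^0(\mathcal V_j(E)\otimes K^i)=0$.*

*Proof.* We first find one bundle $V$ of rank $r$ and determinant $I$ for which all these groups vanish. It need not be stable.

Choose $\psi:\mathbb P^2\to\mathbb P^r$ given by $r+1$ independent forms of degree $r$ with no common zero. Choose a finite map $\varpi:X\to\mathbb P^2$ given by a net in $|lK|$, where $l$ is a large multiple of $r$. Let
$$V_0=(\psi\varpi)^*T_{\mathbb P^r}(-1).$$
The bundle $\mathbb P(V_0)$ of one-dimensional quotients consists of the pairs $(x,\Lambda)$, where $\Lambda$ is a hyperplane containing $\psi\varpi(x)$. It is covered by the curves $C_\Lambda\in|rlK|$ obtained by fixing $\Lambda$. On such a curve, $Q$ is trivial and $Q'$ is the pull-back of $T_\Lambda(-1)$.

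For general $\Lambda$, the curve $\psi^{-1}\Lambda$ is smooth and connected, and its image spans $\Lambda$. So $\psi^*T_\Lambda(-1)$ is globally generated and has no trivial quotient. Hence all its quotient bundles have slope at least $1/r$. Pulling back by $\varpi$, we get $\mu_{\min}(Q'|_{C_\Lambda})\ge l^2K^2/r$.

A non-zero section of $\mathcal V_j(V_0)\otimes K^i$ is a section of $\operatorname{Sym}^j\operatorname{Hom}(Q',Q)\otimes K^i$ on $\mathbb P(V_0)$. Restricting it to a general $C_\Lambda$ and comparing slopes gives $i\cdot rlK^2\ge jl^2K^2/r$. Thus $i\ge jl/r^2$.

To correct the determinant, fix, independently of $l$, a smooth curve $A\in|reK-I|$ and an integer $e'$ with $e'K-A$ effective. Let $V$ be the kernel of a surjection from $V_0$ onto a line bundle on $A$, tensored by $K^{e-l}$. Then $\det V=I$ and $\operatorname{ad}V\subset\operatorname{ad}V_0(A)$. Hence $\mathcal V_j(V)\subset\mathcal V_j(V_0)\otimes K^{je'}$. For $l>r^2(e'+2)$, the bundle $V$ has the required vanishing.

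We now deform, by a standard device (compare [OG2, §1]). Fix a smooth $C\in|5K|$. Pass repeatedly to the kernel of a general one-dimensional quotient at a general point off $C$. Each step lowers the dimension of the space of traceless maps $F\to F(6K)$, as long as that space is non-zero. So for large $d$ there is $F_0\subset V$ of finite colength with $c_2(F_0)=d-1$ and $\operatorname{Hom}(F_0,F_0(6K))_0=0$.

By (1.2), a general deformation of $F_0$ has stable restriction to $C$, and so is $\mu$-stable. By irreducibility of the moduli space, $F_0$ is the special fiber of a family over a discrete valuation ring whose generic fiber lies in $Z$.

If the lemma failed for $(i,j)$, the generic fiber would have a non-zero section. Multiply it by a suitable power of the uniformizer and restrict it to the special fiber. We obtain a non-zero section of $\mathcal V_j(V)\otimes K^i$ outside a finite set. It extends over $X$, contradicting the choice of $V$. ∎

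**Proposition 2.4.** *Let $d$ be large. Let $T\subset S$ be an irreducible closed subvariety that dominates $Z$. Let $v$ be the valuation given by multiplicity on $\widetilde M$ along the preimage of $T$ in $\Xi$. Then $a(v)\le r$, and*
$$\operatorname{ord}_v\omega_s\le12km\qquad\text{for every non-zero } s\in H^0(U,m\lambda).$$

*Proof.* The preimage of $T$ has codimension at most three in $\widetilde M$, and $\Xi$ has discrepancy $r-2$. So $a(v)\le r$.

Let $j$ be the order of $s$ along $\Xi$, and take $E\in Z$ general. By (2.3) and (2.4), the leading coefficient of $s$ along $\Xi$ restricts on $\Xi_E$ to a non-zero section
$$\sigma\in H^0(X,\mathcal V_j(E)\otimes K^{mr+j}).$$
Lemma 2.3 gives $j\le mr$. Choose $x$ with $(E,x)\in T$. Multiplicities do not decrease under specialization or under restriction to smooth subvarieties, so $v(s)\le j+\operatorname{ord}_x\sigma$.

For each smooth $C\in|5K|$, Lemma 1.1(1) and (1.2) show that the bundles in $Z$ with non-semistable restriction to $C$ have codimension at least two. So for our general $E$, the smooth curves on which $E$ is not semistable have codimension at least two in $|5K|$. The curves through $x$ form a hyperplane. Hence a general one is smooth, has $E|_C$ semistable, and has $\sigma|_C\ne0$.

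On this curve $\mathcal V_j(E)$ is semistable of degree zero. Therefore
$$\operatorname{ord}_x\sigma\le(mr+j)\,K\cdot C\le10mrK^2 .$$
Altogether, $\operatorname{ord}_v\omega_s=v(s)+m\,a(v)\le m(2r+10rK^2)\le12km$. ∎

## 3. Bijectivity of $\Phi$

We return to the two spaces $M$ and $M'$, and mark everything attached to $M'$ with a prime. Put $k=\max(rK_X^2,\,r'K_{X'}^2)$ and take $d$ and $d'$ large.

Let $f:M\dashrightarrow M'$ be birational. We use it to identify the function fields, and choose a common smooth projective model $W$. By Proposition 1.5, for suitable $m$, both $U^\circ$ and $U'^\circ$ are open subsets of the same $m$-canonical image $Y$. On their intersection, $\lambda$ and $\lambda'$ both equal $\frac1m\mathcal O_Y(1)$.

Suppose the center of a valuation $v$ meets $U^\circ$. Then some regular $m$-canonical form has order exactly $m\,a(v)$ at $v$. By Lemma 1.4(1) for $M'$, every such form has order at least $m\,a'(v)$. Hence
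$$a'(v)\le a(v), \tag{3.1}$$
and equality holds if the center also meets $U'^\circ$.

**Lemma 3.1.** *For general $E\in Z$, the image of $\{E\}\times X$ in $Y$ is contained in $U'^\circ$.*

*Proof.* Otherwise there is an irreducible $T\subset S$ that dominates $Z$ and maps into $Y\setminus U'^\circ$. Let $v$ be the valuation of Proposition 2.4.

Fix one of the divisors $\Theta'$ on $U'$. For a suitable $m_1$, there is a section of $m_1\lambda'$ with divisor $(m_1/\epsilon')\Theta'$. By Proposition 1.5 it defines a regular form $\omega$ on $W$. Apply Proposition 2.4 to $\omega$ on $M$, and Lemma 1.4 to $\omega$ on $M'$. We get
$$12k\ \ge\ \frac{\operatorname{ord}_v\omega}{m_1}\ =\ \frac{v(\Theta')}{\epsilon'}+a'(v)\ \ge\ \Bigl(\frac1{\epsilon'}-1\Bigr)o'(v).$$
By (1.3), the integer $o'(v)$ is zero. By (3.1), $a'(v)\le r\le k$. So Lemma 1.4(3) shows that the center of $v$ meets $U'^\circ$. But its center in $Y$ is the closure of the image of $T$, a contradiction. ∎

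**Proposition 3.2.** *We have $r=r'$ and $\Delta=\Delta'$. There is a triple $(\varphi,\pm,L)\in\mathcal S$ with the following property. For general $E\in Z$, put $E'=\varphi_*(E^\pm\otimes L)$. Then $f$ induces an isomorphism $\tilde f$ from a neighborhood of $\Xi_E$ in $\widetilde M$ onto a neighborhood of $\Xi'_{E'}$ in $\widetilde M'$. It carries $\Xi$ to $\Xi'$, and it maps $\Xi_E$ onto $\Xi'_{E'}$ over $\varphi$.*

*Proof.* We first compare the ranks. For $u\in U^\circ$, consider the minimum of $a(v)+1$ over all divisorial $v$ with center $u$. Since $M^\circ$ is smooth, this minimum is the codimension of $\gamma^{-1}(u)$. So (3.1) gives
$$\dim\gamma^{-1}(u)=\dim\gamma'^{-1}(u)\qquad\text{for }u\in U^\circ\cap U'^\circ .$$
Take $u$ in the image of $S$, as Lemma 3.1 permits. Lemma 1.1(3) then gives $r-1\ge r'-1$. By symmetry $r=r'$. The same description of the fibers now shows that the images of $S$ and $S'$ coincide in $U^\circ\cap U'^\circ$.

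Let $U^*$ be the open subset of $U^\circ\cap U'^\circ$ over which the fibers have dimension at most $r-1$. Both $\widetilde M$ and $\widetilde M'$ are projective over $U^*$, once restricted to it.

Consider a valuation $v$ whose center in $U^*$ is the image of $S$. Its center in $M$ lies in $B$, which is smooth of codimension $r-1$. So $a(v)\ge r-2$, with equality only for $v=\operatorname{ord}_\Xi$. The same holds for $M'$. By (3.1), $\operatorname{ord}_\Xi=\operatorname{ord}_{\Xi'}$.

By (2.4), $-\Xi$ is relatively ample. Hence, over $U^*$,
$$\widetilde M=\operatorname{Proj}\bigoplus_{j\ge0}\{y\in\mathcal O_{U^*}:\operatorname{ord}_\Xi y\ge j\},$$
and similarly for $\widetilde M'$. Thus $f$ lifts to an isomorphism $\tilde f$ over $U^*$ carrying $\Xi$ to $\Xi'$. It preserves the fibers of $\Xi\to S$, and so descends to an isomorphism $\bar f$ between open subsets of $S$ and $S'$. By Lemma 3.1, the domain of $\bar f$ contains $\{E\}\times X$ for general $E$.

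The map $\bar f$ preserves both the canonical class and $\lambda$. By (2.3), we have equalities of $\mathbb Q$-line bundles
$$\bar f^*(K_{Z'}+K_{X'})=K_Z+K_X,\qquad \bar f^*(K_{Z'}+rK_{X'})=K_Z+rK_X .$$
Since $r\ge2$, it follows that $\bar f^*K_{Z'}=K_Z$. This class is trivial on $\{E\}\times X$, while $K_{Z'}$ is positive on complete curves. So $\bar f$ maps $\{E\}\times X$ into a single fiber $\{E'\}\times X'$. Being a closed embedding, the resulting map $X\to X'$ is an isomorphism $\varphi$. There are only finitely many such isomorphisms, so $\varphi$ does not depend on $E$.

Finally, $\tilde f$ identifies the flag bundles $\Xi_E$ and $\Xi'_{E'}$ over $\varphi$. For $r\ge3$, the only fiberwise extremal contractions of $\Xi_E$ are those to $\mathbb P(E)$ and $\mathbb P(E^\vee)$. For $r=2$ we have $\Xi_E=\mathbb P(E)$. Hence $\varphi^*E'\cong E^\pm\otimes L$ for some line bundle $L$.

Comparing determinants leaves finitely many possibilities for $(\pm,L)$, so one of them serves for all general $E$. Comparing the discriminants of $E$ and $E'$ gives $\Delta-2r=\Delta'-2r$. ∎

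It remains to pass from the boundary back to the whole moduli space. In the next two statements we take $M'=M$.

**Lemma 3.3.** *Let $E$ be a general point of $M$ or of $Z$. If a triple $(\varphi,\pm,L)\in\mathcal S$ satisfies $\varphi_*(E^\pm\otimes L)\cong E$, then it is $(\mathrm{id},+,\mathcal O)$.*

*Proof.* The set $\mathcal S$ is finite, so we may fix the triple. Take a general $C\in|5rK|$. If $\varphi\ne\mathrm{id}$, then $\varphi(C)\ne C$. By Lemma 1.1(1) and (1.2), the bundles $E|_C$ and $E|_{\varphi(C)}$ vary independently. So one cannot determine the other, and $\varphi=\mathrm{id}$.

Now (1.2) and semicontinuity give $\operatorname{Hom}(V,V^\pm\otimes L)\ne0$ for every $V\in\operatorname{Bun}(C)$. Take $V=\bigoplus A_i$, where the $A_i$ are general line bundles of equal degree with product $I|_C$.

If the sign is $-$, then $r\ge3$. The line bundles $A_i^{-1}A_j^{-1}L$ then have degree zero and are non-trivial, a contradiction. If the sign is $+$, then $L$ is torsion, and the non-vanishing forces $L|_C\cong\mathcal O_C$. Since $\pi_1(C)\to\pi_1(X)$ is onto, $L$ is trivial. ∎

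**Proposition 3.4.** *Let $f\in\operatorname{Bir}(M)$. If the induced map $\bar f$ of $S$ is the identity, then $f$ is the identity.*

*Proof.* For general $E$, $\tilde f$ acts on $\Xi_E$ by an automorphism over $X$. As above, this automorphism comes from an isomorphism $E\cong E^\pm\otimes L$. By Lemma 3.3 it comes from an automorphism of the simple bundle $E$, so it is trivial. Thus $\tilde f$ fixes $\Xi$ pointwise wherever it is defined.

The differential of $\tilde f$ along $\Xi_E$ is therefore the identity on $T_\Xi$. On the normal line bundle it is a scalar $\zeta$, which is constant because $\Xi_E$ is complete. If $\zeta\ne1$, its eigenline splits the sequence of Lemma 2.2. Hence $\zeta=1$, and the differential is unipotent.

Since $M$ is of general type, $\operatorname{Bir}(M)$ is finite [Ma]. So $\tilde f$ has finite order, and its differential at a general point of $\Xi$ is the identity. An automorphism of finite order is linearizable at a fixed point. Therefore $f$ is the identity. ∎

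*Proof of the Main theorem.* Choose $N$ so that all the preceding results hold for $d,d'\ge N$. The set $\mathcal S$ is finite, and $\Phi:\mathcal S\to\operatorname{Bir}(M,M')$ is injective by Lemma 3.3.

Proposition 3.2 gives a map in the opposite direction, sending $f$ to a triple that describes $\bar f$. If $f_1$ and $f_2$ have the same triple, then $f_2^{-1}f_1$ induces the identity on $S$. By Proposition 3.4, $f_1=f_2$. So $\operatorname{Bir}(M,M')$ also injects into $\mathcal S$. The two sets are thus finite of the same cardinality, and $\Phi$ is bijective. ∎

**Remark.** 1. The lower bound for $d$ depends on the second moduli space only through the integer $k$. We have not made this bound effective.

2. The proof does not cover minimal surfaces of general type that contain $(-2)$-curves. In that case, one expects elementary transformations along these curves to give further birational maps, so the list $\mathcal S$ would have to be enlarged. Whether the function field still determines the surface is left open.
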